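\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent PROOF. }
\newcommand{\qed}{\hspace{1cm}\ensuremath{\Box}\medskip}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wl}{w_{\mathrm{loc}}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\numberwithin{equation}{section}

\title{A local-global principle for quadratic forms\\ over function fields of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
Over the function field of a curve over a complete discretely valued field, the isotropy of a quadratic form in three or more variables can be read off from the completions. We prove that in dimension $d$ the completions determine the Witt index up to an error bounded in terms of $d$ alone. It follows that the $u$-invariant theorem of Harbater, Hartmann and Krashen holds in every dimension, up to an additive constant.
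\end{quote}

\section{Introduction}

Let $K$ be a complete discretely valued field with valuation ring $\OO$, uniformizer $\pi$ and residue field $k$ of characteristic other than $2$. Let $F$ be a finitely generated extension of $K$, and let $\Omega_F$ be the set of discrete valuations of rank one on $F$ that are nonnegative on $\OO$. For a nondegenerate quadratic form $q$ over $F$, we write $w(q)$ for its Witt index and $q_v$ for its extension to the completion $F_v$, and we put
\[
\wl(q)=\min_{v\in\Omega_F}w(q_v).
\]
The failure of the local-global principle in dimension $d$ is measured by
\[
\Delta_d=\sup\big(\wl(q)-w(q)\big),
\]
the supremum being over all $K$, all $F$ of transcendence degree at most $d$ over $K$, and all $q$. We shall establish the following bounds.

\begin{theorem}\label{main}
For every $d\ge1$ we have $2^{d-1}\le\Delta_d<2(d+1)8^d$.
\end{theorem}

The $u$-invariant $u(L)$ of a field $L$ is the supremum of the dimensions of the anisotropic quadratic forms over $L$. Let $u_d(L)$ be the supremum of the $u$-invariants of the extensions of $L$ of transcendence degree at most $d$. It makes no difference whether these extensions are required to be finitely generated.

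\begin{theorem}\label{uinv}
For every $d\ge0$ we have
\[
2u_d(k)\le u_d(K)\le 2u_d(k)+6(d+1)8^d.
\]
In particular, $u_d(K)$ is finite if and only if $u_d(k)$ is finite.
\end{theorem}

The case of curves is well understood. Parimala and Suresh \cite{PS} found the $u$-invariant of the function field of a nondyadic $p$-adic curve, and Harbater, Hartmann and Krashen \cite{HHK} proved by patching that $u_1(K)=2u_1(k)$ in general. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} showed that the local-global principle for isotropy holds for forms in at least three variables and can fail for binary forms; thus $\Delta_1=1$. Mehmeti extended patching to Berkovich curves \cite{M1} and to neighbourhoods of certain fibres of relative curves \cite{M2}.

In higher dimensions, Leep \cite{Leep} proved that $u_d(K)=2^{d+2}$ for $p$-adic $K$. His argument rests on a theorem of Heath-Brown \cite{HB} about systems of quadratic forms, and it does not apply to a general residue field. Auel and Suresh \cite{AS} gave counterexamples to the exact local-global principle for function fields of dimension two or more over algebraically closed fields. As far as we know, neither the finiteness of $\Delta_d$ nor the last assertion of Theorem \ref{uinv} was known for any $d\ge2$. We do not decide whether the additive constant in Theorem \ref{uinv} can be removed.

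The lower bound in Theorem \ref{main} comes from a Pfister form on a product of elliptic curves. For the upper bound we work on the Berkovich space of a projective model of $F$, where we glue local hyperbolic planes into a large subspace that is approximately hyperbolic everywhere. On this subspace, with coordinates restricted to sections of high degree, the equation $q=0$ becomes a finite system over $\OO$ whose reduction is linear and surjective. Hensel's lemma then gives a zero.

\section{The residue forms}

We use the following classical facts, for which see \cite{Lam}. The Witt index is unchanged by a field extension of odd degree. Over a complete nonarchimedean field of residue characteristic other than $2$, a diagonal form with unit coefficients has the same Witt index as its reduction. If moreover the valuation is discrete with uniformizer $t$, and $q_0$ and $q_1$ are two such forms, then Springer's theorem gives
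\begin{equation}\label{springer}
w(q_0\perp tq_1)=w(\overline{q}_0)+w(\overline{q}_1).
\end{equation}

\begin{lemma}\label{res}
Let $A$ be a regular local ring in which $2$ is invertible, with regular parameters $t_1,\ldots,t_r$, where $r\ge1$. Let $v$ be the valuation on its fraction field given by the order at the maximal ideal. Suppose that $q$ is the orthogonal sum of forms $t^\epsilon q_\epsilon$, where $\epsilon\in\{0,1\}^r$ and each $q_\epsilon$ is diagonal with coefficients in $A^\times$. Then
\[
w(q)\le w(q_v)\le\sum_\epsilon w(\overline{q}_\epsilon).
\]
\end{lemma}

\pf Let $\kappa$ be the residue field of $A$. The valuation $v$ has uniformizer $t_1$ and residue field $\kappa(s_2,\ldots,s_r)$, where $s_j=t_j/t_1$. The two residue forms of $q$ are the sums of the forms $s_2^{\epsilon_2}\cdots s_r^{\epsilon_r}\overline{q}_\epsilon$ over the $\epsilon$ of even and of odd weight, respectively. In either sum, $\epsilon$ is determined by $\epsilon_2,\ldots,\epsilon_r$. The Witt index cannot decrease on passing to $\kappa((s_2))\cdots((s_r))$, so the result follows by repeated use of (\ref{springer}). \qed

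\section{The lower bound}

\subsection{Preliminaries}

Our example combines two known devices: functions on an elliptic curve with multiplicative reduction that are everywhere locally squares, as in \cite{CTPS}, and Gabber's degeneration argument for products of elliptic curves \cite[Appendix]{CT}, which is also used in \cite{AS}.

Take $K=\mathbb{C}((\pi))$, and let $\lambda_1,\ldots,\lambda_d\in1+\pi\OO$ be algebraically independent over $\mathbb{C}$. Let $E_i$ be the elliptic curve
\[
y^2=x(x-1)(x-\lambda_i).
\]
Adjoining $\sqrt{x}$ defines an \'etale double cover of $E_i$. For an extension $L$ of $K$, the fibre of this cover over $P_i\in E_i(L)$ has a class $\alpha(P_i)\in L^\times/L^{\times2}$. This class is $x(P_i)$ if $x(P_i)\ne0,\infty$. Otherwise it is trivial, because $\lambda_i$ is a square in $K$. To a tuple $P=(P_1,\ldots,P_d)$ we attach the Pfister form
\[
\phi_P=\langle1,-\alpha(P_1)\rangle\otimes\cdots\otimes\langle1,-\alpha(P_d)\rangle.
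\]

\begin{lemma}\label{generic}
If $L=K(E_1\times\cdots\times E_d)$ and $P$ is the generic point, then $\phi_P$ is anisotropic.
\end{lemma}

\pf Since the $\lambda_i$ are algebraically independent, there is a valuation on $K$ of some rank, trivial on $\mathbb{C}$, at which they all have positive value. Let $\kappa$ be its residue field. Take its Gauss extension to $K(x_1,\ldots,x_d)$, and extend this to $L$.

The residues $s_i$ of the functions $y_i/x_i$ satisfy $s_i^2=x_i-1$. They generate an extension of $\kappa(x_1,\ldots,x_d)$ of degree $2^d=[L:K(x_1,\ldots,x_d)]$, so the residue field of $L$ is $\kappa(s_1,\ldots,s_d)$. The reduction of $\phi_P$ is the tensor product of the forms $\langle1,-(s_i^2+1)\rangle$. This is anisotropic, by Lemma \ref{res} at the point where every $s_i$ equals $\sqrt{-1}$. Hence so is $\phi_P$. \qed

\subsection{The proof of the lower bound}

Among the finitely generated extensions of $K$ over which some $\phi_P$ is anisotropic, choose a field $F$ of least transcendence degree. This degree is at most $d$, by Lemma \ref{generic}. We claim that $\phi_P$ is isotropic over $F_v$ for every $v\in\Omega_F$.

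Suppose first that $v(\pi)>0$. Then each $\alpha(P_i)$ is a square in $F_v$. To see this we may assume that $x=x(P_i)\ne0,\infty$. If $v(x-1)>0$, then $x$ is a square. If not, then $(x-\lambda_i)/(x-1)$ has residue $1$ and so is a square, and the equation of $E_i$ shows again that $x$ is a square.

Suppose next that $v(\pi)=0$, so that $v$ is trivial on $K$. The reduction $\overline{P}$ is defined over a finitely generated extension of $K$ of smaller transcendence degree than $F$, so $\phi_{\overline{P}}$ is isotropic. Since the covers are \'etale, $\alpha(P_i)$ is represented by a unit whose reduction represents $\alpha(\overline{P}_i)$. The claim follows by Hensel's lemma.

An isotropic Pfister form is hyperbolic. Thus $\wl(\phi_P)=2^{d-1}$ while $w(\phi_P)=0$, and so $\Delta_d\ge2^{d-1}$.

\section{The upper bound}

\subsection{Preliminaries}

If $F$ is finite over $K$, then it is complete and there is nothing to prove. We therefore let $F$ have transcendence degree exactly $d\ge1$, and we put
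\[
h=2(d+1)4^d.
\]
Splitting off a hyperbolic plane does not change $\wl(q)-w(q)$. It is thus enough to prove that a form $q=\langle a_1,\ldots,a_n\rangle$ is isotropic whenever
\begin{equation}\label{hyp}
\wl(q)\ge2^dh.
\end{equation}
We write $b(x,x')=\sum a_ix_ix_i'$, so that $q(x)=b(x,x)$.

We choose a model by means of Gabber's refinement of de Jong's theorem on alterations \cite[Theorems 2.4 and 3.5]{IT}.

\begin{theorem}\label{gabber}
Let $\mathcal{X}$ be an integral scheme, flat and projective over $\OO$, and let $Z$ be a proper closed subset. Then there are a regular integral scheme $\mathcal{X}'$, projective over $\OO$, and a surjective morphism $\mathcal{X}'\to\mathcal{X}$, generically finite of odd degree, such that the preimage of $Z$ lies in a strict normal crossings divisor.
\end{theorem}

An extension of $F$ of odd degree preserves both (\ref{hyp}) and $w(q)$. We may therefore assume that $F$ is the function field of a regular projective $\OO$-scheme $\mathcal{X}$ on which the divisors of the $a_i$ are supported on a strict normal crossings divisor.

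For an integral projective variety $X$ over $K$, let $\Xan$ denote its Berkovich space \cite[\S3.4]{Ber}. A point $\xi\in\Xan$ consists of a scheme point $z\in X$ and a real absolute value on the residue field $\kappa(z)$ extending that of $K$. We write $\HH(\xi)$ for the completion of $\kappa(z)$. The space $\Xan$ is compact and Hausdorff.

The next lemma extends $q$ across the locus where it degenerates.

\begin{lemma}\label{sheaf}
There are an integral projective variety $X$ over $K$ with function field $F$, a very ample invertible sheaf $\LL\subset F$, and a coherent sheaf $\VV\subset F^n$ with $b(\VV,\VV)\subset\LL$, such that for every $\xi\in\Xan$ the fibre $\VV\otimes\HH(\xi)$ contains an orthogonal sum of $h$ hyperbolic planes.
\end{lemma}

\noindent Here the form on the fibre is defined up to a scalar, and it may be degenerate.

\medskip

\pf Let $X_0$ be the generic fibre of $\mathcal{X}$, and let $D$ be the normal crossings divisor on it. By a stratum we mean $X_0$ itself or an irreducible component of an intersection of components of $D$. For a stratum $Z$, let $C(Z)$ be the set of components of $D$ containing $Z$. Then $|C(Z)|\le d$, and the strata containing $Z$ correspond to the subsets of $C(Z)$.

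Let $z\in X_0$, let $Z$ be the smallest stratum containing $z$, and let $t$ be a tuple of local equations at $z$ for the members of $C(Z)$. Let $m$ be a vector of nonnegative integers indexed by $C(Z)$. Consider the $a_i$ whose orders along $C(Z)$ are congruent to $m$ modulo $2$. For each of them there is a Laurent monomial $g_i$ in $t$ such that $a_ig_i^2/t^m$ is a unit at $z$. The residues of these units are the coefficients of a diagonal form $q_{z,m}$ over $\kappa(z)$, well defined up to a scalar.

We call $m$ \emph{good for} $Z$ if $Z=X_0$, or if $w(q_{\zeta,m})\ge2^{d-|C(Z)|}h$ at the generic point $\zeta$ of $Z$. This condition depends only on $m$ modulo $2$. A good vector $m$ has two properties.
\begin{enumerate}
\item[(a)] If $Z'\subset Z$ is a smaller stratum, then $m$ extends to a good vector for $Z'$.
\item[(b)] If $Z$ is the smallest stratum containing $z$, and $z$ is not the generic point of $X_0$, then $w(q_{z,m})\ge h$.
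\end{enumerate}
For (a), apply Lemma \ref{res} to $q_{\zeta,m}$ and the local ring of $Z$ at the generic point of $Z'$. Among the $2^{|C(Z')|-|C(Z)|}$ residue forms, choose one of largest Witt index. For (b), we may assume that $z\ne\zeta$, and we apply the same lemma to the local ring of $Z$ at $z$, where there is only one residue form. When $Z=X_0$, both arguments use the lower bound for $w(q_v)$ given by (\ref{hyp}).

We next construct, for each stratum $Z$, a set $M_Z$ of nonnegative vectors indexed by $C(Z)$. It will be the upward closure of a set of good vectors, and $M_{Z'}$ will project onto $M_Z$ whenever $Z'\subset Z$. Let $M_{X_0}$ consist of the empty vector. Proceeding by induction on codimension, let $M_{Z'}$ be the upward closure of the set of good vectors for $Z'$ whose projections lie in $M_Z$ for every stratum $Z\supsetneq Z'$.

To check surjectivity, let $m\in M_Z$ be good. By (a), we may extend it to a good vector $m'$ for $Z'$ whose new coordinates are as large as we please. Given a stratum $Z''\supsetneq Z'$, let $Z_0\supset Z'$ correspond to $C(Z)\cap C(Z'')$. By induction, the projection of $m$ lies in $M_{Z_0}$ and is the projection of an element of $M_{Z''}$. As $M_{Z''}$ is upward closed, it contains the projection of $m'$ once the new coordinates are large enough. Hence $m'\in M_{Z'}$.

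The monomials $t^m$ with $m\in M_Z$ therefore define a nonzero coherent ideal sheaf $\mathcal{J}$ on $X_0$. Let $X$ be the normalization of the blowup of $\mathcal{J}$, and put
\[
\LL=\mathcal{J}\OO_X,\qquad \VV=\bigoplus_{i=1}^n\{g\in F: a_ig^2\in\LL\}.
\]
Since $X$ is normal, each summand is the sheaf of a Weil divisor, and $b(\VV,\VV)\subset\LL$.

Let $\xi\in\Xan$ lie over $z\in X_0$. If $z$ is not the generic point, then $\LL$ is generated at $\xi$ by some $t^m$ with $m$ good. The functions $g_i$ above are local sections of the corresponding summands of $\VV$. Hence the fibre contains $q_{z,m}\otimes\HH(\xi)$, and (b) applies.

If $z$ is the generic point, then the fibre is $q\otimes\HH(\xi)$. By properness, the valuation ring of $\HH(\xi)$ dominates the local ring of $\mathcal{X}$ at a point of the special fibre. By Lemma \ref{res} and (\ref{hyp}), the Witt indices of the residue forms of $q$ at that point have sum at least $2^dh$. Their hyperbolic planes lift to $\HH(\xi)$.

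Finally, we make $\LL$ very ample by replacing $\VV$ and $\LL$ with $\VV(A)$ and $\LL(2A)$ for a sufficiently ample Cartier divisor $A$. \qed

\subsection{Tools}

Let $S=\bigoplus_{m\ge0}S_m$, where $S_m=H^0(X,\LL^m)$. This is a finitely generated graded domain of dimension $d+1$. Fix a basis $(\ell_i)$ of $S_1$, and give $\LL$ the continuous metric $|\cdot|$ on $\Xan$ for which $\max_i|\ell_i|=1$ everywhere. This induces a metric on every power of $\LL$. Logarithms are taken to the base $|\pi|^{-1}$.

The first lemma gives a refinement of any open cover by $d+1$ collections of disjoint sets, as in Ostrand \cite{Ost}, with each collection defined by a single section. Its proof uses Tate's device of taking products of sections \cite{Tate} and the elementary part of the dimension bound of Bieri and Groves \cite{BG}.

\begin{lemma}\label{cover}
Let an open cover of $\Xan$ be given. Then there are $c\ge1$ and $y_0,\ldots,y_d\in S_c$ such that
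\begin{equation}\label{metric}
|\pi|^c\le\max_j|y_j|\le|\pi|^{-c}
\end{equation}
everywhere, and such that each set
\[
W_j=\{\xi\in\Xan:|y_j|=\max_i|y_i|\}
\]
is a finite disjoint union of compact sets, each contained in a member of the cover.
\end{lemma}

\pf By a \emph{family} we mean a finite sequence $z_1,\ldots,z_Q$ of sections of the same degree $r\ge1$ with no common zero. Its \emph{cells} are the compact sets on which a given $|z_l|$ is maximal. The products of one member from each of several families form a family, whose cells are the intersections of their cells.

Let $\xi\ne\xi'$, and choose $\ell\in S_1$ vanishing at neither point. Some regular function on $\{\ell\ne0\}$ has different absolute values at the two points. Comparing a power of it with a power of $\pi$, we find sections $f$ and $g$ of the same degree $r$ such that $|f|<|g|$ at $\xi$ and $|f|>|g|$ at $\xi'$. For large $N$, no cell of the family consisting of $f$, $g$ and the $\pi^N\ell_i^r$ contains both points. As cells are closed, the same holds for all pairs near $(\xi,\xi')$.

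By Lebesgue's covering lemma, the diagonal has an open neighbourhood $\mathcal{N}$ such that every set $T$ with $T\times T\subset\mathcal{N}$ lies in a member of the cover. The complement of $\mathcal{N}$ is compact. A finite product of the families just constructed therefore has each of its cells in a member of the cover. After multiplying by the family $(\ell_i^N)$ with $N$ large, we may assume also that $\log\max_l|z_l|$ lies in $[-r/4,r/4]$ everywhere, where $r$ is the new degree.

Let $\epsilon\in\mathbb{Q}^Q$ be small, and consider the sets on which $\log|z_l|+\epsilon_l$ is maximal. By compactness, each still lies in a member of the cover. Any $d+2$ of the $z_l$ satisfy a nonzero homogeneous relation $\sum c_\beta z^\beta=0$ over $K$; we fix one for each choice of indices. At a point common to the corresponding $d+2$ sets, these $z_l$ do not vanish, and two terms of the relation have the same absolute value. This forces
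\[
(\beta-\beta')\cdot\epsilon=\log|c_\beta/c_{\beta'}|
\]
for some $\beta\ne\beta'$. We choose $\epsilon$ off these finitely many hyperplanes, so that no point lies in $d+2$ of the sets.

Now replace $z_l$ by $\pi^{-N\epsilon_l}z_l^N$, where $N$ is large and clears the denominators of $\epsilon$, and again write $r$ for the degree. At each point, let $\tau_1\ge\tau_2\ge\cdots$ be the numbers $\log|z_l|$ in decreasing order, with $\tau_j=-\infty$ for $j>Q$. If $\epsilon$ is small enough and then $N$ is large enough, compactness gives the following.
\begin{enumerate}
\item[(i)] Each set $\{\log|z_l|\ge\tau_1-(d+3)!\}$ lies in a member of the cover.
\item[(ii)] We have $\tau_{d+2}<\tau_1-(d+3)!$ everywhere.
\item[(iii)] We have $|\tau_1|\le r/2$ everywhere, and $(d+3)!\le r/2$.
\end{enumerate}

For $1\le j\le d+1$, let $\sigma_j$ be the $j$th elementary symmetric function of the $z_l$, and put
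\[
\gamma_j=(j+1)!,\qquad \mu_j=\frac{\tau_1+\cdots+\tau_j}{j}+\gamma_j,\qquad
y_{j-1}=\left(\pi^{-j\gamma_j}\sigma_j\right)^{(d+1)!/j}.
\]
These sections have degree $c=(d+1)!\,r$. Moreover $\log|y_{j-1}|\le(d+1)!\,\mu_j$, with equality if $\tau_j>\tau_{j+1}$.

Suppose that, at some point, $\mu_j$ is the largest of $\mu_1,\ldots,\mu_{d+1}$. From $\mu_j\ge\mu_1$ we get
\begin{equation}\label{near}
\tau_j\ge\tau_1-j\gamma_j\ge\tau_1-(d+3)!.
\end{equation}
We claim that $\tau_j>\tau_{j+1}$. For $j=d+1$ this follows from (ii). For $j\le d$, equality would give
\[
\mu_{j+1}\ge\tau_1-j\gamma_j+\gamma_{j+1}>\tau_1+\gamma_j\ge\mu_j,
\]
which is impossible. Consequently $\max_j\log|y_{j-1}|=(d+1)!\max_j\mu_j$, and (\ref{metric}) follows from (iii).

It also follows that $\mu_j$ is largest throughout $W_{j-1}$. The set of indices of the $j$ largest $|z_l|$ is therefore well defined and locally constant on $W_{j-1}$. It divides $W_{j-1}$ into finitely many disjoint compact sets. By (\ref{near}) and (i), each lies in a member of the cover. \qed

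Let $y_0,\ldots,y_d$ be as in Lemma \ref{cover}. They have no common zero, so they are algebraically independent and $S$ is finite over $K[y]=K[y_0,\ldots,y_d]$. The set $W_j$ is an affinoid domain in the affine variety $\{y_j\ne0\}$, whose coordinate ring is dense in the affinoid algebra. In an affinoid algebra, each open and closed subset of the spectrum is defined by an idempotent, and an element vanishing nowhere on the spectrum is invertible \cite[\S\S1.2 and 7.4]{Ber}. This gives the following approximation statement.

\begin{lemma}\label{runge}
Let $T$ be open and closed in $W_j$, and let $g$ be a regular function on $\{y_j\ne0\}$ with no zero on $T$. Then the function equal to $1/g$ on $T$ and to $0$ on $W_j\setminus T$ is a uniform limit on $W_j$ of regular functions on $\{y_j\ne0\}$.
\end{lemma}

For a local section $f$ of $\LL^m$, where $m\in\mathbb{Z}$, we define a second metric by
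\[
\|f\|=|f|\Big/\max_j|y_j|^{m/c}.
\]
Let $Y_1,\ldots,Y_J$ be the monomials of degree $d+1$ in $y_0,\ldots,y_d$. They lie in $S_e$, where $e=(d+1)c$, and their number is
\[
J=\binom{2d+1}{d}\le4^d.
\]
Let $R=\bigoplus R_m$ be the integral closure of $\OO[y]$ in $S$. Since $\OO$ is excellent, $R$ is a finite graded $\OO[y]$-module. In particular, each $R_m$ is free of finite rank over $\OO$.

\begin{lemma}\label{lattice}
\emph{(a)} If $f\in S_m$ and $\|f\|\le1$ everywhere, then $f\in R_m$.

\emph{(b)} Let $N_0\ge0$ be fixed. For all sufficiently large $N$ we have
\[
R_{2e(N+N_0)+1}=\sum_{\nu=1}^JY_\nu^{N+2N_0}R_{eN+1}.
\]
\end{lemma}

\pf For (a), take any extension of the Gauss absolute value on $K(y)$ to the fraction field of $S$. Its restriction to $F$ is a point of $\Xan$ at which all the $|y_j|$ are equal, so the function $f^c/y_0^m$ has absolute value at most $1$ there. Hence every conjugate of $f$ over $K(y)$ has absolute value at most $1$. The coefficients of the minimal polynomial of $f$ lie in $K[y]$ and have Gauss norm at most $1$, so they lie in $\OO[y]$.

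For (b), let $R$ be generated over $\OO[y]$ by homogeneous elements of degree at most $c_0$. The left-hand side is spanned by products of these generators with monomials $y^\beta$ satisfying
\[
\beta_0+\cdots+\beta_d\ge2(d+1)(N+N_0)-c_0.
\]
Put $N'=N+2N_0$. For large $N$ this sum is at least $(2d+1)N'$, whence $\sum_j\lfloor\beta_j/N'\rfloor>d$. Thus $y^\beta$ is divisible by $Y_\nu^{N'}$ for some $\nu$. \qed

\subsection{The proof of the upper bound}

A \emph{pair} $(x,x')$ will consist of sections of $\VV$ and of $\VV\otimes\LL^{-1}$ over an open set $\{g\ne0\}$, where $g\in S$ is homogeneous of positive degree. We seek pairs $(x_\nu,x_\nu')$, for $1\le\nu\le J$, that satisfy
\begin{equation}\label{approx}
|b(x_\nu,x_\rho)|<|\pi|^2,\qquad |b(x_\nu',x_\rho')|<|\pi|^2,\qquad |b(x_\nu,x_\rho')-\delta_{\nu\rho}|<|\pi|^2.
\end{equation}
The three expressions are sections of $\LL$, $\LL^{-1}$ and $\OO_X$, respectively.

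\medskip

We first solve these inequalities locally. By induction on $\nu$, we construct finite open covers $\mathcal{U}_\nu$ of $\Xan$ and attach to each member a pair defined on its closure, with the following properties.
\begin{enumerate}
\item[(A)] No point lies in the closures of more than $d+1$ members of $\mathcal{U}_\nu$.
\item[(B)] The pair attached to $U\in\mathcal{U}_\nu$ satisfies (\ref{approx}), with $\rho=\nu$, on $U$.
\item[(C)] If $\nu\ne\rho$, the pairs attached to $U\in\mathcal{U}_\nu$ and $U'\in\mathcal{U}_\rho$ satisfy (\ref{approx}) on $U\cap U'$.
\end{enumerate}

Suppose that $\mathcal{U}_1,\ldots,\mathcal{U}_{\nu-1}$ have been constructed, and let $\xi\in\Xan$. By (A), the members of these covers whose closures contain $\xi$ carry at most $2(d+1)(\nu-1)<h$ vectors in all. Orthogonality to these vectors imposes fewer than $h$ linear conditions on the sum of $h$ hyperbolic planes given by Lemma \ref{sheaf}.

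Every vector in a hyperbolic space lies in a hyperbolic plane. Hence a hyperplane in a sum of $s$ hyperbolic planes contains a sum of $s-1$ of them. It follows that the fibre at $\xi$ contains a hyperbolic plane orthogonal to all the vectors in question.

The image of the stalk of $\VV$ is dense in the fibre. We may therefore approximate a hyperbolic basis of this plane by a pair which satisfies the required inequalities at $\xi$, and hence on a neighbourhood of $\xi$. We shrink the neighbourhood so that it meets no member of an earlier cover whose closure does not contain $\xi$.

Apply Lemma \ref{cover} to the cover formed by these neighbourhoods. For each $j$, enlarge the compact pieces of $W_j$ to open sets with disjoint closures, each closure lying in one of the neighbourhoods. The resulting open sets, with the pairs that they inherit, form $\mathcal{U}_\nu$. This completes the induction.

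\medskip

We now pass to global sections. Apply Lemma \ref{cover} once more, to the cover by the sets $U_1\cap\cdots\cap U_J$ with $U_\nu\in\mathcal{U}_\nu$. From here on, $y_j$, $W_j$, $Y_\nu$, $\|\cdot\|$ and $R$ refer to this application. For each $\nu$, choose $j(\nu)$ such that $y_{j(\nu)}$ divides $Y_\nu$.

For each piece $T$ of $W_{j(\nu)}$, take the pair attached to a member of $\mathcal{U}_\nu$ containing $T$. By (B) and (C), these piecewise defined pairs satisfy (\ref{approx}) on $W_{j(\nu)}\cap W_{j(\rho)}$ for all $\nu$ and $\rho$.

Write the first vector of the pair on $T$ as $s_T/g_T$, where the section $s_T$ and the function $g_T$ are regular on $\{y_{j(\nu)}\ne0\}$ and $g_T$ has no zero on $T$. By Lemma \ref{runge}, there are regular functions $\theta_T$ uniformly close to $1/g_T$ on $T$ and to $0$ on the other pieces. Put $x_\nu=\sum_T\theta_Ts_T$, and define $x_\nu'$ in the same way. These sections are regular on $\{y_{j(\nu)}\ne0\}$. If the approximations are close enough, then by compactness they still satisfy (\ref{approx}) on $W_{j(\nu)}\cap W_{j(\rho)}$.

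Let $G$ be any of the three sections appearing in (\ref{approx}). By (\ref{metric}) we have $\|G\|<|\pi|$ on $W_{j(\nu)}\cap W_{j(\rho)}$. Choose $N_1$ so that $(Y_\nu Y_\rho)^{N_1}G$ is a global section. The set on which its norm is at least $|\pi|$ is compact and disjoint from $W_{j(\nu)}\cap W_{j(\rho)}$, so $\|Y_\nu Y_\rho\|<1$ on that set. Since $\|Y_\nu Y_\rho\|\le1$ everywhere, we have
\[
\|(Y_\nu Y_\rho)^{N_0}G\|<|\pi|
\]
throughout $\Xan$ for all large $N_0$.

Fix $N_0$ large enough for this to hold for every $\nu$, $\rho$ and $G$, and for
\[
\mathbf{x}_\nu=Y_\nu^{N_0}x_\nu\qquad\mbox{and}\qquad\mathbf{x}_\nu'=Y_\nu^{N_0}x_\nu'
\]
to be global sections. By Lemma \ref{lattice}(a), we have the following congruences in $R$:
\begin{equation}\label{gram}
b(\mathbf{x}_\nu,\mathbf{x}_\rho)\equiv b(\mathbf{x}_\nu',\mathbf{x}_\rho')\equiv0,\qquad
b(\mathbf{x}_\nu,\mathbf{x}_\rho')\equiv\delta_{\nu\rho}Y_\nu^{2N_0}\pmod{\pi R}.
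\end{equation}

\medskip

It remains to find an exact zero. Take $N$ as in Lemma \ref{lattice}(b). For $f_1,\ldots,f_J\in R_{eN+1}$, put
\[
\mathbf{z}=\sum_{\nu=1}^J\left(Y_\nu^N\mathbf{x}_\nu+f_\nu\mathbf{x}_\nu'\right)\in H^0\big(X,\VV\otimes\LL^{e(N+N_0)}\big).
\]
Then $(f_\nu)\mapsto q(\mathbf{z})$ is a polynomial map
\[
R_{eN+1}^{\,J}\longrightarrow R_{2e(N+N_0)+1}
\]
between free $\OO$-modules of finite rank. By (\ref{gram}), its coefficients are congruent modulo $\pi$ to those of the linear map
\[
(f_\nu)\longmapsto2\sum_{\nu=1}^JY_\nu^{N+2N_0}f_\nu,
\]
which is surjective by Lemma \ref{lattice}(b). Hensel's lemma therefore gives $f_1,\ldots,f_J$ for which $q(\mathbf{z})=0$.

Finally, (\ref{gram}) gives $b(\mathbf{z},\mathbf{x}_1')\equiv Y_1^{N+2N_0}\pmod{\pi R}$. This monomial does not lie in $\pi R$, because $\OO[y]$ is integrally closed. Hence $\mathbf{z}$ is a nonzero vector in $F^n$, and $q$ is isotropic. This completes the proof of Theorem \ref{main}.

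\section{The invariant $u_d(K)$}

We now deduce Theorem \ref{uinv}. Let $L$ be a finitely generated extension of $k$ of transcendence degree at most $d$. Start from a Gauss valuation on a rational function field over $K$, and lift minimal polynomials one at a time. This produces an extension $F$ of $K$, of transcendence degree at most $d$, with a discrete valuation having uniformizer $\pi$ and residue field $L$. If $q$ lifts an anisotropic diagonal form over $L$, then $q\perp\pi q$ is anisotropic by (\ref{springer}). Hence $u_d(K)\ge2u_d(k)$. Applying the same argument to $L(t)$ gives
\begin{equation}\label{double}
u_d(k)\ge2u_{d-1}(k)\qquad(d\ge1).
\end{equation}

For the upper bound we use induction on $d$. The case $d=0$ follows from (\ref{springer}). Let $d\ge1$, and let $q$ be anisotropic over a finitely generated extension $F$ of $K$ of transcendence degree at most $d$. By the definition of $\Delta_d$, there is a valuation $v\in\Omega_F$ with $w(q_v)\le\Delta_d$. Its residue field has transcendence degree at most $d$ over $k$ if $v(\pi)>0$, and at most $d-1$ over $K$ if $v(\pi)=0$. By (\ref{springer}),
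\[
\dim q\le u(F_v)+2\Delta_d\le2\max\big(u_d(k),u_{d-1}(K)\big)+2\Delta_d.
\]
The induction hypothesis and (\ref{double}) give $2u_{d-1}(K)\le2u_d(k)+12d\,8^{d-1}$. Together with Theorem \ref{main}, this yields
\[
\dim q\le2u_d(k)+12d\,8^{d-1}+4(d+1)8^d\le2u_d(k)+6(d+1)8^d,
\]
which proves Theorem \ref{uinv}.

\medskip

Theorem \ref{main} also gives an exact local-global principle for high powers of the fundamental ideal $I(F)$ of the Witt ring $W(F)$.

\begin{corollary}
Let $F$ be finitely generated of transcendence degree $d\ge1$ over $K$, and suppose that $2^m\ge4(d+1)8^d$. Then the map $I^m(F)\to\prod_{v\in\Omega_F}W(F_v)$ is injective.
\end{corollary}

\pf An anisotropic form $q$ in the kernel has dimension $2\wl(q)\le2\Delta_d<2^m$. By the theorem of Arason and Pfister \cite[Chapter X]{Lam}, a nonzero anisotropic form in $I^m(F)$ has dimension at least $2^m$. \qed

\begin{thebibliography}{99}

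\bibitem{AS} Auel, A. and Suresh, V. ``Failure of the local-global principle for isotropy of quadratic forms over function fields.'' \emph{Algebra Number Theory} \textbf{18} (2024).

\bibitem{Ber} Berkovich, V.G. \emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, Amer. Math. Soc., Providence, 1990.

\bibitem{BG} Bieri, R. and Groves, J.R.J. ``The geometry of the set of characters induced by valuations.'' \emph{J. Reine Angew. Math.} \textbf{347} (1984), 168--195.

\bibitem{CT} Colliot-Th\'el\`ene, J.-L. ``Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees,'' with an appendix by O. Gabber. \emph{Enseign. Math.} \textbf{48} (2002), 127--146.

\bibitem{CTPS} Colliot-Th\'el\`ene, J.-L., Parimala, R. and Suresh, V. ``Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves.'' \emph{Comment. Math. Helv.} \textbf{87} (2012), 1011--1033.

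\bibitem{HHK} Harbater, D., Hartmann, J. and Krashen, D. ``Applications of patching to quadratic forms and central simple algebras.'' \emph{Invent. Math.} \textbf{178} (2009), 231--263.

\bibitem{HB} Heath-Brown, D.R. ``Zeros of systems of $p$-adic quadratic forms.'' \emph{Compos. Math.} \textbf{146} (2010), 271--287.

\bibitem{IT} Illusie, L. and Temkin, M. ``Expos\'e X. Gabber's modification theorem (log smooth case).'' \emph{Ast\'erisque} \textbf{363--364} (2014).

\bibitem{Lam} Lam, T.Y. \emph{Introduction to Quadratic Forms over Fields}, Amer. Math. Soc., Providence, 2005.

\bibitem{Leep} Leep, D.B. ``The $u$-invariant of $p$-adic function fields.'' \emph{J. Reine Angew. Math.} \textbf{679} (2013), 65--73.

\bibitem{M1} Mehmeti, V. ``Patching over Berkovich curves and quadratic forms.'' \emph{Compos. Math.} \textbf{155} (2019), 2399--2438.

\bibitem{M2} Mehmeti, V. ``Patching over analytic fibers and the local-global principle.'' \emph{Math. Ann.} \textbf{383} (2022).

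\bibitem{Ost} Ostrand, P.A. ``Dimension of metric spaces and Hilbert's problem 13.'' \emph{Bull. Amer. Math. Soc.} \textbf{71} (1965), 619--622.

\bibitem{PS} Parimala, R. and Suresh, V. ``The $u$-invariant of the function fields of $p$-adic curves.'' \emph{Ann. of Math.} \textbf{172} (2010), 1391--1405.

\bibitem{Tate} Tate, J. ``Rigid analytic spaces.'' \emph{Invent. Math.} \textbf{12} (1971), 257--289.

\end{thebibliography}
\end{document}
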